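# On Inverse Backscattering in the Plane for Media with a Variable Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse backscattering problem for the acoustic equation $\nabla\cdot\gamma\nabla\psi+k^2\beta\psi=0$ in $\mathbb R^2$. We prove that backscattering data determine any bounded measurable $\gamma$ whose contrast has one sign, even if $\beta$ is unknown, provided that $\beta-1$ has non-zero mean. No smallness is assumed, and no regularity of the coefficients or of their supports. For a penetrable body the data determine both $\gamma$ and $\beta$, although the Born approximation sees only their sum. We also prove uniqueness for $C^{1,1}$ dielectric cylinders in the TE polarization.

## 1 Introduction

**1.1 Background.** The inverse backscattering problem asks whether a medium is determined by the waves that it returns in the direction from which they came. The problem is formally determined, and global uniqueness is a long-standing question (see [RU] and, for a recent account, [EL]).

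For the Schrödinger equation, local uniqueness near generic potentials was proved by Eskin and Ralston [ER1, ER2]; see also [MU]. Global results are known for generic pairs [S2], for ordered pairs [S1], and for pairs whose difference is angularly controlled [RU]. The convex hull of the support is recovered in [S1, HZ]. A general three-dimensional theorem is claimed in [Ra], but later work treats the question as open.

Less is known when the unknown enters the principal part of the equation. Stefanov and Uhlmann [SU] proved uniqueness for sound speeds close to a constant in three dimensions, and Wang [W] treated even dimensions. We know of no global result for a variable density, nor of any in which two coefficients are recovered.

**1.2 Setting the problem.** We consider the equation

$$\nabla\cdot\gamma\nabla\psi+k^2\beta\psi=0\quad\text{in }\mathbb R^2,\qquad k>0. \tag{1.1}$$

A *medium* is a pair of real functions $\gamma,\beta\in L^\infty(\mathbb R^2)$ such that $\gamma\ge c>0$ and $\gamma=\beta=1$ outside a compact set. In acoustics $1/\gamma$ is the density and $\beta$ is the compressibility. For a non-magnetic dielectric cylinder in the TE polarization, $1/\gamma$ is the permittivity and $\beta=1$. After a dilation, we may assume that $\gamma-1$ and $\beta-1$ are compactly supported in $D=\{|x|<1/2\}$.

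We say that $\gamma$ has *contrast of one sign* if $\gamma\not\equiv1$ and either $\gamma\ge1$ or $\gamma\le1$ almost everywhere. We put

$$b=\int(1-\beta)\,dx .$$

**1.3 Scattering amplitude.** Let $e_\theta(x)=e^{ik\theta\cdot x}$, $\theta\in\mathbb S^1$. By Rellich's lemma and unique continuation [Al], equation (1.1) has a unique solution such that

$$\psi=e_\theta-\frac{e^{i\pi/4}}{\sqrt{8\pi k}}\,f(\hat x,\theta;k)\,\frac{e^{ik|x|}}{|x|^{1/2}}+o(|x|^{-1/2}),\qquad \hat x=x/|x|,$$

with the remainder outgoing. Two media have *the same backscattering data* if their amplitudes $f(-\theta,\theta;k)$ agree for $\theta$ in some arc and $k$ in some interval.

**1.4 Main results.** We prove three global uniqueness theorems.

- Among media with contrast of one sign and $b\ne0$, the data determine $\gamma$ (Theorem 4.2). Both coefficients are merely measurable, and $\beta$ is unknown.
- If, in addition, the medium is a simply connected Lipschitz body in which $\gamma$ is $C^{1,1}$ and stays away from $1$, the data determine $\beta$ as well (Theorem 4.4).
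- If $\beta=1$, the data determine $\gamma$ among $C^{1,1}$ functions with contrast of one sign (Theorem 4.5). This covers all $C^{1,1}$ permittivities that are at least $1$.

The proof has three steps. Continuation around the branch point $k=0$ frees the logarithm in the Green function, which becomes an independent parameter. Scaling this parameter as $k\to0$ isolates the harmonic polynomials of any one degree that are orthogonal for the polarization form of $\gamma$. Finally, the first coefficients of these polynomials at which two media differ must be periodic in the degree, and a growth estimate forces them to vanish.

The structure of scattering on the logarithmic cover in even dimensions is well known; see [CH]. The polarization form and its positivity are taken from [AD]. The growth estimate adapts the classical boundedness of the Hessenberg matrix of orthogonal polynomials. We also use the theorem of Astala and Päivärinta [AP] and the solutions of Bukhgeim [B].

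We do not settle the backscattering problem in general. Our results say nothing about dimension three, about sign-changing or vanishing $\gamma-1$, or about the case $b=0$, $\beta\not\equiv1$.

The direct problem is analysed in Section 3 and the inverse problem in Section 4.

## 2 Basic Notions

**2.1 The integral equation.** For $u,v\in H^1(D)$ put

$$V_k(u,v)=\int(\gamma-1)\nabla u\cdot\nabla\bar v\,dx+k^2\int(1-\beta)\,u\bar v\,dx .$$

We regard $V_ku$ as a compactly supported element of $H^{-1}(\mathbb R^2)$. With $C_E$ Euler's constant, the outgoing Green function is

$$\tfrac i4H_0^{(1)}(k|x|)=G_k(x)+t_0(k)J_0(k|x|),\qquad t_0(k)=\frac i4-\frac{\log(k/2)+C_E}{2\pi}. \tag{2.1}$$

Here $G_k$ is entire in $k^2$, real for real $k$, and $G_0=-(2\pi)^{-1}\log|x|$. Define operators on $H^1(D)$ by

$$\mathsf G_ku=G_k*V_ku,\qquad \mathsf J_ku=J_0(k|\cdot|)*V_ku .$$

The operators $\mathsf G_k-\mathsf G_0$ and $\mathsf J_k$ are compact, and

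$$(I+\mathsf G_k+t_0(k)\mathsf J_k)\psi=e_\theta,\qquad f(\theta',\theta;k)=V_k(\psi,e_{\theta'}).$$

The operator $I+\mathsf G_0$ is invertible. Indeed, $(I+\mathsf G_0)u=h$ means that $u=h+v$, where $v$ vanishes at infinity, $\nabla v\in L^2(\mathbb R^2)$, and

$$\int\gamma\nabla v\cdot\nabla\bar\varphi\,dx=-\int(\gamma-1)\nabla h\cdot\nabla\bar\varphi\,dx \tag{2.2}$$

for all test functions $\varphi$. This problem is solved by the Lax–Milgram lemma. We write $u=u_h$.

The function $u_h$ solves $\nabla\cdot\gamma\nabla u=0$ in $D$ if and only if $h$ is harmonic. Hence the functions $u_h$, with $h$ a harmonic polynomial, are dense among the $H^1(D)$ solutions.

**2.2 The polarization form.** For small real $k$ let

$$M_k(h,h')=V_k\big((I+\mathsf G_k)^{-1}h,h'\big).$$

This form is Hermitian because $G_k$ is real and even. It is also *real*, in the sense that $M_k(\bar h,\bar h')=\overline{M_k(h,h')}$. We mark objects belonging to two media by the indices $1$ and $2$. Substituting $h=(I+\mathsf G^1_k)u^1$ and $h'=(I+\mathsf G^2_k)u^2$ gives

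$$M^1_k(h,h')-M^2_k(h,h')=(V_k^1-V_k^2)(u^1,u^2). \tag{2.3}$$

The form $M=M_0$ is the *polarization form*. By (2.2),

$$M(h,h)=\int(\gamma-1)|\nabla h|^2dx-\int\gamma|\nabla v|^2dx,\qquad \int\gamma|\nabla v|^2dx\le\int\frac{(\gamma-1)^2}{\gamma}|\nabla h|^2dx .$$

So $M(h,h)$ lies between $\int(1-\gamma^{-1})|\nabla h|^2dx$ and $\int(\gamma-1)|\nabla h|^2dx$, as in [AD].

Write $z=x_1+ix_2$, and put $h_m=z^m/m$ and $h_{-m}=\bar h_m$ for $m\ge1$. Let $\mathcal P_N$ be the span of the $h_m$ with $1\le|m|\le N$, and let $\mathcal P=\bigcup_N\mathcal P_N$. We call a real Hermitian form $M$ on $\mathcal P$ *admissible* if, for one choice of sign,

$$c\|h\|^2\le\pm M(h,h)\le C\|h\|^2,\qquad \|h\|^2:=\int w|\nabla h|^2dx=2\int w\,(|\partial h|^2+|\bar\partial h|^2)\,dx, \tag{2.4}$$

where $w\ge0$ is bounded, supported in $D$, and not almost everywhere zero.

If $\gamma$ has contrast of one sign, its polarization form is admissible with $w=|\gamma-1|$. The norm (2.4) has no cross term between the holomorphic and antiholomorphic parts of $h$. This is the reason why $w$ needs no regularity.

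We identify a form with its matrix $(M(h_l,h_m))_{m,l\ne0}$. For an admissible form this matrix is bounded on $\ell^2$, since $\|h_m\|\le C2^{-|m|}$.

**2.3 Orthogonal harmonic polynomials.** Let $M$ be admissible and $|l|=N\ge1$. Let $p_l\in h_l+\mathcal P_{N-1}$ be the polynomial that is $M$-orthogonal to $\mathcal P_{N-1}$. Let $v_l\in\mathcal P_N$ be defined by $M(v_l,h_m)=\delta_{ml}$ for $1\le|m|\le N$. Put

$$d_N=\big(M(p_l,p_m)\big)_{m,l=\pm N},\qquad W_{ml}=\begin{cases}\text{the coefficient of }h_m\text{ in }p_l,&|m|<|l|,\\ M(v_l,h_m),&|m|\ge|l|.\end{cases}$$

Then $W_{ml}=\delta_{ml}$ if $|m|=|l|$. Since $M$ is real, $W_{-m,-l}=\overline{W_{ml}}$, and the two diagonal entries of $d_N$ are equal.

Let $W_m^{(N)}$ be the row $(W_{m,N},W_{m,-N})$. Expanding $h_l$ in the polynomials $p_j$, we find

$$M(h_l,h_m)=\sum_{N\le\min(|m|,|l|)}W_m^{(N)}d_NW_l^{(N)*}. \tag{2.5}$$

For $|l|<|j|$ the relation $M(v_l,p_j)=0$ reads

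$$W_{jl}+\overline{W_{lj}}+\sum_{|l|<|m|<|j|}W_{ml}\overline{W_{mj}}=0. \tag{2.6}$$

Define the shift $S$ on $\mathcal P$ by $Sh_m=h_{m+1}$ and $Sh_{-m}=0$ for $m\ge1$. For $N,n\ge1$ put

$$H_{N,n}=M(v_{N+1},Sp_{N+n})=W_{N+n+1,N+1}+\overline{W_{N,N+n}}+\sum_{N<m<N+n}W_{m+1,N+1}\overline{W_{m,N+n}}. \tag{2.7}$$

**PROPOSITION 2.1.** *The numbers $H_{N,n}$ are bounded. Suppose that $T$ is a real Hermitian form on $\mathcal P$ with*

$$|T(h,h')|\le C\|h\|\,\|h'\|. \tag{2.8}$$

*Then the derivatives at $s=0$ of the numbers $H_{N,n}$ for the forms $M+sT$ are also bounded.*

Indeed, let $\sigma_N>0$ be the least $L^2(w\,dx)$ norm of a monic holomorphic polynomial of degree $N-1$. Since $|z|\le1$ on $D$, the sequence $\sigma_N$ does not increase. Since $\partial Sh=z\,\partial h$ and $\bar\partial Sh=0$, we also have $\|Sh\|\le\|h\|$.

The polynomial $p_N$ minimizes $|M(h,h)|$ on $h_N+\mathcal P_{N-1}$, so $\|p_N\|\le C\sigma_N$. By (2.4), the coefficient of $h_N$ in any $h\in\mathcal P_N$ has modulus at most $\|h\|/\sigma_N$. The polynomial $v_N$ represents this coefficient, so $\|v_N\|\le C/\sigma_N$. Thus $|H_{N,n}|\le C\sigma_{N+n}/\sigma_{N+1}\le C$.

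For the derivatives, note that $\dot p_N\in\mathcal P_{N-1}$ satisfies $M(\dot p_N,\cdot)=-T(p_N,\cdot)$ on $\mathcal P_{N-1}$. Likewise $\dot v_N\in\mathcal P_N$ satisfies $M(\dot v_N,\cdot)=-T(v_N,\cdot)$ on $\mathcal P_N$. Hence $\|\dot p_N\|\le C\|p_N\|$ and $\|\dot v_N\|\le C\|v_N\|$, and the same estimate applies. ∎

## 3 The Direct Problem

**3.1 Continuation around zero frequency.** We replace $t_0(k)$ by a free parameter $t\in\mathbb C$. Wherever the inverse exists, put

$$F(k,t,\theta)=V_k\big((I+\mathsf G_k+t\mathsf J_k)^{-1}e_\theta,\,e_{-\theta}\big).$$

For complex $k$, the function $\overline{e_{-\theta}}$ is to be read as $e^{ik\theta\cdot x}$. The backscattering amplitude equals $F(k,t_0(k),\theta)$.

**PROPOSITION 3.1.** *Let two media have the same backscattering data. Then, for all $k>0$ outside a countable set, $F^1(k,t,\theta)=F^2(k,t,\theta)$ for all $\theta$ and all $t$ at which both sides are defined.*

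*Proof.* The amplitude is real-analytic in $\theta$. By the analytic Fredholm theorem it is meromorphic in $\log k\in\mathbb C$. So the two amplitudes agree for all $\theta$ and for all $\log k$ outside a discrete set.

Adding $2\pi in$ to $\log k$ leaves $\mathsf G_k$, $\mathsf J_k$, $V_k$ and $e_\theta$ unchanged, and replaces $t_0$ by $t_0-in$. Hence, for $k>0$ outside a countable set, $F^1=F^2$ at $t=t_0(k)+s$ for all $s\in i\mathbb Z$.

Fix such a $k$. The operators $B_j=(I+\mathsf G^j_k+t_0\mathsf J^j_k)^{-1}\mathsf J^j_k$ are of trace class, by (3.1) below. Both $\det(I+sB_j)$ and $\det(I+sB_j)(I+sB_j)^{-1}$ are entire in $s$. They are bounded by $\prod_n(1+|s|s_n(B_j))$, where the $s_n$ are the singular values [GK]. Therefore

$$\det(I+sB_1)\det(I+sB_2)\,(F^1-F^2)(k,t_0+s,\theta)$$

is an entire function of exponential type zero. It vanishes on $i\mathbb Z$, so by Jensen's formula it vanishes identically. ∎

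**3.2 Partial waves.** Put $\kappa=k/2$, $\varepsilon_0=1$, and $\varepsilon_m=\kappa^{|m|}/(|m|-1)!$ for $m\ne0$. Define $h_m(k)$ by

$$\varepsilon_mh_m(k)=J_{|m|}(k|x|)\,e^{im\arg z}.$$

These functions are entire in $k^2$, and their $H^1(D)$ norms are $O(2^{-|m|})$ for $|k|\le1$. Moreover, $h_m(0)=h_m$ for $m\neq0$, and $h_0(k)=1-k^2|x|^2/4+O(k^4)$. With $\theta=(\cos\phi,\sin\phi)$, the addition formulae give

$$e_\theta=\sum_m i^{|m|}e^{-im\phi}\varepsilon_mh_m(k),\qquad \mathsf J_ku=\sum_m\varepsilon_m^2V_k(u,h_m(k))\,h_m(k). \tag{3.1}$$

For small $k$, the matrix $\mathsf M_{ml}=M_k(h_l(k),h_m(k))$ is a bounded operator on $\ell^2(\mathbb Z)$, analytic in $k^2$. Let $\varepsilon=\operatorname{diag}(\varepsilon_m)$ and $X=(I+t\,\varepsilon\mathsf M\varepsilon)^{-1}$. The resolvent identity and (3.1) yield

$$tF(k,t,\theta)=\sum_{m,l}i^{|m|+|l|}(I-X)_{ml}\,e^{i(m-l)\phi}.$$

So for two media with the same data, Proposition 3.1 gives

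$$\sum_{m-l=\nu}i^{|m|+|l|}(X^1-X^2)_{ml}=0,\qquad\nu\in\mathbb Z. \tag{3.2}$$

All limits $k\to0$ below avoid the exceptional countable set. Since $M_k$ is real and Hermitian, $X_{ml}=X_{-l,-m}$.

Assume from now on that $\gamma$ has contrast of one sign. We fix an integer $N$ and a number $\tau\ne0$, and set

$$t=\tau\varepsilon_N^{-2}.$$

The index $0$ is eliminated by a Schur complement. The block of $X$ with $m,l\ne0$ is $(I+t\varepsilon\widetilde{\mathsf M}\varepsilon)^{-1}$, where

$$\widetilde{\mathsf M}_{ml}=\mathsf M_{ml}-\frac{\mathsf M_{m0}\mathsf M_{0l}}{\mathsf M_{00}+t^{-1}} .$$

The row and the column of $\mathsf M$ with index $0$ are $O(k^2)$, because $\nabla h_0(k)=O(k^2)$. We distinguish two cases.

*Case I: $b\ne0$ and $N\ge2$.* Here $\mathsf M_{00}=bk^2+O(k^4)$ and $t^{-1}=O(k^4)$. Therefore

$$\widetilde{\mathsf M}=M+k^2M'+O(k^4), \tag{3.3}$$

where $M'$ is a real Hermitian form that does not depend on $N$ or $\tau$.

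*Case II: $\beta=1$, $\gamma$ is continuous, and $N\ge3$.* Now $V_k$ annihilates constants. Writing $r^2=|x|^2$, we get

$$\mathsf M_{m0}=-\tfrac14k^2M(r^2,h_m)+O(k^4),\qquad \mathsf M_{00}=\tfrac1{16}k^4M(r^2,r^2)+O(k^6).$$

Since $t^{-1}=O(k^6)$, it follows that $\widetilde{\mathsf M}=M^\flat+O(k^2)$, where

$$M^\flat(h,h')=M(h,h')-\frac{M(h,r^2)\,M(r^2,h')}{M(r^2,r^2)} .$$

The form $M^\flat$ is admissible. Indeed, $|M^\flat(h,h)|$ is comparable to $\min_a\|h+ar^2\|^2$. The weight $w=|\gamma-1|$ is bounded below on some disc, and there $\Delta(h+ar^2)=4a$. Hence $|a|\le C\|h+ar^2\|$, and so $\|h\|\le C\|h+ar^2\|$.

**3.3 Low-frequency asymptotics.** For $m\ne0$ let $g(m)=\big||m|-N\big|$. Put $\rho_m=\varepsilon_m/\varepsilon_N$ if $|m|\ge N$, and $\rho_m=\varepsilon_N/\varepsilon_m$ if $|m|<N$. Then

$$\rho_m=c_m\kappa^{g(m)},\qquad c_m=\frac{(\min(|m|,N)-1)!}{(\max(|m|,N)-1)!}\le\frac1{g(m)!}.$$

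Let $\mathsf N$ be a bounded matrix with non-zero indices. For $l\neq0$ consider the following system for $y\in\ell^2$:

$$\rho_m^2y_m+\tau(\mathsf Ny)_m=\delta_{ml}\quad(|m|<N),\qquad y_m+\tau\rho_m^2(\mathsf Ny)_m=\delta_{ml}\quad(|m|\ge N). \tag{3.4}$$

Given a solution, put $Y_{ml}=-y_m$ for $|m|<N$, and $Y_{ml}=\tau(\mathsf Ny)_m$ for $|m|\ge N$. Direct substitution shows that the vector

$$x_m=\delta_{ml}\mathbf 1_{|m|\ge N}-\rho_m\rho_lY_{ml} \tag{3.5}$$

satisfies $\varepsilon x=\varepsilon_N\rho_ly$ and is the $l$-th column of $(I+t\varepsilon\mathsf N\varepsilon)^{-1}$. The advantage of (3.4) is that it is regular at $k=0$.

Let us solve (3.4) for $k=0$, when $\mathsf N=M$ is any admissible form. We identify $y$ with the polynomial $\sum y_mh_m$, and write $d=d_N$ and $W_m=W_m^{(N)}$. Let $y^0$ be the polynomial defined by

$$\tau M(y^0,h_m)=\delta_{ml}\quad(|m|<N),\qquad y^0_m=\delta_{ml}\quad(|m|\ge N).$$

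It is a Laurent monomial in $\tau$. The first and the last groups of equations force $y=y^0-\sum_{j=\pm N}\xi_jp_j$. The two equations with $|m|=N$ then become

$$(I+\tau d)\xi=\tau\big(M(y^0,h_j)\big)_{j=\pm N}.$$

We compute the right-hand side.

- If $|l|\ge N$, then $M(y^0,h_j)=M(y^0,p_j)=M(h_l,p_j)$, and the right-hand side is $\tau dW_l^*$.
- If $|l|<N$, then $M(y^0,p_j)=0$, and the right-hand side is $-W_l^*$.

In particular, the system is uniquely solvable whenever $I+\tau d$ is invertible. Furthermore,

$$Y_{ml}=\tau M(y^0,h_m)-\tau W_md\,\xi\quad(|m|\ge N),\qquad Y_{ml}=-y_m^0+W_m\xi\quad(|m|<N).$$

Using $\tau d(I+\tau d)^{-1}=I-(I+\tau d)^{-1}$, we obtain in all four cases

$$Y_{ml}=-W_m(I+\tau d)^{-1}W_l^*+(\text{a Laurent polynomial in }\tau). \tag{3.6}$$

For such $\tau$, the operator $Y=Y(\mathsf N,k,\tau)$ is bounded and analytic in $(\mathsf N,k)$ near $(M,0)$.

We apply this with $\mathsf N=\widetilde{\mathsf M}$. The entries of $X$ with a zero index are found from the equation

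$$(\mathsf M_{00}+t^{-1})X_{0l}=t^{-1}\delta_{0l}-\sum_{m\ne0}\mathsf M_{0m}\varepsilon_mX_{ml}.$$

For $l\ne0$ we use $\varepsilon x=\varepsilon_N\rho_ly$. For $l=0$ we then use the symmetry of $X$ and the bound $\varepsilon_m\rho_m\le\varepsilon_N$. In Case I this gives

$$X_{0l}=X_{-l,0}=O(\varepsilon_N\rho_l)\quad(l\ne0),\qquad X_{00}=O(\kappa^{2N-2}). \tag{3.7}$$

In Case II the same bounds hold with an extra factor $\kappa^{-2}$.

Now let $0\le n<N$, and let $\nu=n$ or $\nu=2N-n$. Since $g$ is the distance to $\{\pm N\}$, the minimum of $g(m)+g(l)$ over $m-l=\nu$ equals $n$. It is attained exactly at the pairs

$$\begin{aligned}(m,l)&=(\pm N+j,\ \pm N-n+j)&&\text{if }\nu=n,\\ (m,l)&=(N-j,\ -N+n-j)&&\text{if }\nu=2N-n,\end{aligned}\qquad 0\le j\le n. \tag{3.8}$$

For an admissible form $M$ we define, summing over the pairs (3.8),

$$\Phi_{N,\nu}(M;\tau)=\sum i^{|m|+|l|}c_mc_l\,W_m^{(N)}(I+\tau d_N)^{-1}W_l^{(N)*}.$$

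**THEOREM 3.2.** *Let two media with contrasts of one sign have the same backscattering data. Let $n\ge0$ and $\nu\in\{n,2N-n\}$.*

*(i) If $b_1b_2\ne0$ and $N\ge\max(n+1,2)$, then $\Phi_{N,\nu}(M^1;\cdot)=\Phi_{N,\nu}(M^2;\cdot)$.*

*(ii) Suppose that $b_1b_2\ne0$, that $M^1=M^2=M$, and that $T=M'^1-M'^2$ satisfies (2.8). If $N\ge n+3$, then $\partial_s\Phi_{N,\nu}(M+sT;\cdot)=0$ at $s=0$.*

*(iii) If $\beta_1=\beta_2=1$, the $\gamma_j$ are continuous, and $N\ge n+3$, then $\Phi_{N,\nu}(M^{\flat1};\cdot)=\Phi_{N,\nu}(M^{\flat2};\cdot)$.*

*Proof.* Insert (3.5) into (3.2). By (3.7), the terms with a zero index are $O(\kappa^{2N-n})$ if $n\ge1$ and $O(\kappa^{2N-2})$ if $n=0$, with a loss of $\kappa^{-2}$ in Case II. They are thus $o(\kappa^n)$ in (i) and (iii), and $o(\kappa^{n+2})$ in (ii).

In (i) and (iii), divide by $\kappa^n$ and let $k\to0$. Only the pairs (3.8) survive. By (3.6), the difference of the two functions $\Phi_{N,\nu}$ is a Laurent polynomial in $\tau$. It is regular at $\tau=0$ and vanishes at infinity, so it is zero.

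In (ii), formula (3.3) gives

$$Y^1-Y^2=k^2\,\partial_sY(M+sT,0,\tau)\big|_{s=0}+o(k^2).$$

Divide by $\kappa^{n+2}$ and argue in the same way. ∎

## 4 The Inverse Problem

**4.1 A recurrence in the degree.** Let $A$ be any quantity built from an admissible form. In this subsection $[A]$ has one of two meanings: the difference of the values of $A$ for two admissible forms, or the derivative of $A$ along $M+sT$ at $s=0$, where $T$ satisfies (2.8). In both cases the bracket is linear, and $[A]=[B]=0$ implies $[AB]=0$.

**PROPOSITION 4.1.** *Let $N_0\ge1$. Suppose that $[\Phi_{N,n}]=[\Phi_{N,2N-n}]=0$ for all $n\ge0$ and $N\ge\max(N_0+n,2)$. Then $[d_N]=0$ for $N\ge\max(N_0,2)$, and $[W_{ml}]=0$ for $|m|,|l|\ge N_0$.*

*Proof.* The functions $(-1)^N\Phi_{N,0}$ and $(-1)^N\Phi_{N,2N}$ are the trace and an off-diagonal entry of $(I+\tau d_N)^{-1}$. Differentiating at $\tau=0$ gives $[d_N]=0$.

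For $W_{ml}$ we use induction on the gap $n=\big||m|-|l|\big|$. The case $n=0$ is trivial. Let $n\ge1$, and assume the claim for all smaller gaps. By (2.6),

$$[W_{jl}]=-[\overline{W_{lj}}]\qquad\text{if }|j|=|l|+n,\quad|l|\ge N_0. \tag{4.1}$$

Take $N\ge N_0+n$ and put $\tau=0$. The pairs (3.8) with $0<j<n$ involve only smaller gaps, so their brackets vanish.

For $\nu=2N-n$, the two remaining pairs give the same term, a non-zero multiple of $W_{N-n,-N}$. Hence $[W_{N-n,-N}]=0$. By (4.1) and the symmetry of $W$, the claim holds for all entries with gap $n$ whose indices have opposite signs.

For $\nu=n$, the four remaining pairs give

$$2i^{2N+n}\Big(c_{N+n}[W_{N+n,N}]+(-1)^nc_{N-n}[\overline{W_{N-n,N}}]\Big)=0 .$$

Put

$$x_N=\frac{(N-1)!}{(N+n-1)!}\,[W_{N+n,N}],\qquad N\ge N_0 .$$

In view of (4.1), the preceding relation says that

$$x_{N+n}=(-1)^nx_N,\qquad N\ge N_0. \tag{4.2}$$

On the other hand, (2.7), (4.1) and the induction hypothesis give

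$$[H_{N,n}]=[W_{N+n+1,N+1}]-[W_{N+n,N}].$$

Sum this over $n$ consecutive values of $N$. By Proposition 2.1 and (4.2), the quantity

$$x_N\left((-1)^n\frac{(N+2n-1)!}{(N+n-1)!}-\frac{(N+n-1)!}{(N-1)!}\right)$$

is bounded as $N\to\infty$. The modulus of the second factor tends to infinity: it behaves like $2N^n$ for odd $n$ and like $n^2N^{n-1}$ for even $n$. But $|x_N|$ is periodic by (4.2). So $x_N=0$ for all $N\ge N_0$. Together with (4.1) and the symmetry of $W$, this completes the induction. ∎

By (2.5), the conclusion of Proposition 4.1 implies that the form $[M]$ has finite rank on $\mathcal P$.

**4.2 Recovery of the density.** Consider two media with contrasts of one sign, with $b_1b_2\ne0$, and with the same data. Theorem 3.2(i) and Proposition 4.1 with $N_0=1$ show that they have the same matrix $W$ and the same $d_N$ for $N\ge2$.

It remains to find $d_1$. Take $t=\tau\kappa^{-2}$ with $\tau$ not real. As $k\to0$, the operator $t\varepsilon\mathsf M\varepsilon$ converges in trace norm to $\tau(4b\oplus d_1\oplus0)$. The three blocks correspond to $m=0$, $|m|=1$ and $|m|\ge2$. Let $e$ be the entry of $d_1$ with indices $(1,-1)$. By (3.2) with $\nu=2$ and $\nu=0$, the two media have the same functions

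$$\frac{\tau e}{\det(I+\tau d_1)}\qquad\text{and}\qquad\frac1{1+4\tau b}-\operatorname{tr}(I+\tau d_1)^{-1}.$$

The first function determines $e$. If $e\ne0$, it also determines $\operatorname{tr}d_1$, and hence $d_1$. If $e=0$, then $d_1=\lambda I$ with $\lambda\ne0$. In that case $\lambda$ is the only number $\mu$ for which $(1+\tau\mu)^{-1}$ occurs in the second function with a negative coefficient. So $d_1$ is determined in both cases.

Formula (2.5) now gives $M^1=M^2$ on $\mathcal P$. By (2.3) and the density statement of subsection 2.1,

$$\int_D(\gamma_1-\gamma_2)\nabla u^1\cdot\nabla\overline{u^2}\,dx=0$$

for all $H^1(D)$ solutions of $\nabla\cdot\gamma_j\nabla u^j=0$. This means that $\gamma_1$ and $\gamma_2$ have the same Dirichlet-to-Neumann map on $\partial D$. By [AP], two real $L^\infty$ conductivities on a disc that are bounded away from zero and have the same Dirichlet-to-Neumann map coincide. We have proved our main result.

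**THEOREM 4.2.** *Let $(\gamma_1,\beta_1)$ and $(\gamma_2,\beta_2)$ be bounded measurable media in $\mathbb R^2$. Suppose that each $\gamma_j$ has contrast of one sign and that $\int(1-\beta_j)\,dx\ne0$ for $j=1,2$. If the media have the same backscattering data, then $\gamma_1=\gamma_2$ almost everywhere.*

**4.3 Forms of finite rank.** The other two theorems need the following analogue of Luecking's finite rank theorem [L]; see [AR] for related questions. The proof uses Bukhgeim's solutions [B], here with several critical points. Averaging over the position of the critical points follows [BIY].

**PROPOSITION 4.3.** *Let $B$ be a disc and $Q_1,Q_2,q\in L^\infty(B)$. Suppose that the form $\int_Bq\varphi_1\varphi_2\,dx$ has finite rank on the pairs of $L^2(B)$ solutions of $(-\Delta+Q_j)\varphi_j=0$. Then $q=0$.*

*Proof.* Let the rank be less than $m$, and suppose that $q\ne0$. Place the origin at a density point of $\{q\ne0\}$. For $|\zeta|<1$ and large $\lambda$ put

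$$P=(z^m-\zeta)^2,\qquad E=e^{i\lambda(P+\bar P)}.$$

Let $\mathcal C$ and $\bar{\mathcal C}$ be the Cauchy transforms on $B$, so that $\bar\partial\mathcal C=\partial\bar{\mathcal C}=I$. For $0\le j,j'<m$ put $a=z^{m-1+j}$ and $a'=\bar z^{\,m-1+j'}$. The functions

$$\varphi_1=e^{i\lambda P}(a+r),\qquad \varphi_2=e^{i\lambda\bar P}(a'+r')$$

are solutions provided that

$$r=\tfrac14\,\mathcal C\bar E\bar{\mathcal C}EQ_1(a+r),\qquad r'=\tfrac14\,\bar{\mathcal C}\bar E\mathcal CEQ_2(a'+r'). \tag{4.3}$$

The Cauchy transforms are compact on $L^2(B)$. By non-stationary phase, $\bar E\to0$ weakly-$*$ as $\lambda\to\infty$, uniformly in $\zeta$. Hence $\mathcal C\bar E\bar{\mathcal C}$ and $\bar{\mathcal C}\bar E\mathcal C$ tend to zero in norm. So (4.3) is solvable for large $\lambda$, with

$$\|r\|_{L^2}\le C\|\bar{\mathcal C}(EQ_1a)\|_{L^2},\qquad \|r'\|_{L^2}\le C\|\mathcal C(EQ_2a')\|_{L^2}.$$

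We claim that if $|\chi(z)|\le C|z|^{m-1}$, then

$$\int_{|\zeta|<1}\|\mathcal C(E\chi)\|^2_{L^2(B)}\,d\zeta=O(\lambda^{-4/3}), \tag{4.4}$$

and likewise for $\bar{\mathcal C}$. Fix $z$ and substitute $\eta=y^m$ in the integral over $y$ that defines $\mathcal C(E\chi)(z)$. Up to a unimodular factor, this integral becomes the Fourier transform, at the frequency $4\lambda\bar\zeta$, of a function of $\eta$. The $L^{3/2}$ norm of that function is bounded uniformly in $z$, since

$$\int_B|y|^{(m-1)/2}|z-y|^{-3/2}dy\le C .$$

By the Hausdorff–Young inequality, the $L^3(d\zeta)$ norm of $\mathcal C(E\chi)(z)$ is $O(\lambda^{-2/3})$. This proves (4.4).

We have $\varphi_1\varphi_2=E(a+r)(a'+r')$. Insert (4.3) into $\int qEa'r$ and move the outer Cauchy transform onto $qEa'$. This gives

$$\Big|\int qEa'r\,dx\Big|\le C\|\mathcal C(Eqa')\|_{L^2}\|\bar{\mathcal C}(EQ_1a)\|_{L^2}.$$

The terms with $ar'$ and $rr'$ are also bounded by products of two such norms. By (4.4), all three terms are $O(\lambda^{-4/3})$ in $L^1(d\zeta)$. The remaining term is

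$$\int qEaa'\,dx=m^{-2}\int A_{jj'}(\eta)\,e^{2i\lambda\operatorname{Re}(\eta-\zeta)^2}d\eta,\qquad A_{jj'}(\eta)=\sum_{z^m=\eta}q(z)z^j\bar z^{\,j'}.$$

Convolution with $(2\lambda/\pi)e^{2i\lambda\operatorname{Re}\eta^2}$ is a unimodular Fourier multiplier that tends strongly to the identity on $L^2$. Thus the $m\times m$ matrices $(2\lambda m^2/\pi)\int q\varphi_1\varphi_2\,dx$ converge to $A(\zeta)$ in $L^1(|\zeta|<1)$.

These matrices are singular, so $\det A=0$ almost everywhere in the unit disc. But $\det A(\eta)$ equals $\prod_{z^m=\eta}q(z)$ times the squared modulus of a Vandermonde determinant. It is therefore non-zero on a set of positive measure near $0$, by the choice of the origin. This is a contradiction. ∎

**4.4 Recovery of the compressibility.** We call a medium a *penetrable body* if there is a bounded simply connected Lipschitz domain $\Omega$ with two properties. First, $\gamma=\beta=1$ outside $\Omega$. Second, $\gamma$ agrees in $\Omega$ with a positive function $\tilde\gamma\in C^{1,1}(\mathbb R^2)$ that does not take the value $1$ on $\overline\Omega$. Nothing more is assumed about $\beta\in L^\infty(\Omega)$.

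**THEOREM 4.4.** *Let two penetrable bodies with $b_1b_2\ne0$ have the same backscattering data. Then $\Omega_1=\Omega_2$, $\gamma_1=\gamma_2$ and $\beta_1=\beta_2$.*

*Proof.* By Theorem 4.2 the bodies have the same $\gamma$, and hence the same $\Omega$, $M$ and $u_h$. We first compute $T=M'^1-M'^2$.

Let $\mathsf L^j$ be the coefficient of $k^2$ in the matrix $\mathsf M^j$. We regard it as a form on $\mathcal P\oplus\mathbb C$, the index $0$ corresponding to the constant $1$. By (2.3),

$$(\mathsf L^1-\mathsf L^2)(h,h')=-\int(\beta_1-\beta_2)u_h\overline{u_{h'}}\,dx .$$

The expansion of $h_0(k)$ gives

$$\mathsf L^j(h,1)=-\frac12\int(\gamma-1)\nabla u_h\cdot x\,dx+\int(1-\beta_j)u_h\,dx . \tag{4.5}$$

Since $\mathsf L^j(1,1)=b_j\ne0$, there is a unique constant $a_j(h)$ such that $\mathsf L^j(h+a_j(h),1)=0$. The form $M'^j$ is the Schur complement of $\mathsf L^j$. Hence

$$M'^j(h,h')=\mathsf L^j\big(h+a_1(h),\,h'+a_2(h')\big)\qquad\text{for both }j=1,2 .$$

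Putting $U^j_h=u_h+a_j(h)$, we obtain

$$T(h,h')=-\int_\Omega(\beta_1-\beta_2)\,U^1_h\,\overline{U^2_{h'}}\,dx. \tag{4.6}$$

The right-hand side of (4.5) vanishes when $u_h$ is replaced by $U_h^j$. Together with $b_j\ne0$ and the Poincaré inequality in $\Omega$, this gives $\|U^j_h\|_{L^2(\Omega)}\le C\|\nabla u_h\|_{L^2(\Omega)}$. The last norm is at most $C\|h\|$, by (2.2) and because $|\gamma-1|$ is bounded below in $\Omega$. So $T$ satisfies (2.8).

Theorem 3.2(ii) and Proposition 4.1 with $N_0=3$ show that $T$ has finite rank. By (4.6), the form $\int_\Omega(\beta_1-\beta_2)u_h\overline{u_{h'}}\,dx$ has finite rank on harmonic polynomials.

The functions $u_h|_\Omega$ are dense among the $H^1(\Omega)$ solutions $U$ of $\nabla\cdot\gamma\nabla U=0$. Indeed, $h=U+G_0*V_0U$ is a harmonic function in $H^1(\Omega)$, and $U=u_h$. Its derivatives $\partial h$ and $\overline{\bar\partial h}$ belong to the Bergman space of the Jordan domain $\Omega$, where polynomials are dense by the Farrell–Markushevich theorem. So $h$ is an $H^1(\Omega)$ limit of harmonic polynomials. By (2.2), the map $h\mapsto u_h$ is continuous on $H^1(\Omega)$.

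Finally, take a disc $B\supset\overline D$ and put $Q=\tilde\gamma^{-1/2}\Delta\tilde\gamma^{1/2}\in L^\infty(B)$. If $(-\Delta+Q)\varphi=0$ in $B$, then $U=\tilde\gamma^{-1/2}\varphi$ is an $H^1$ solution in $\Omega$. Proposition 4.3 applies with $Q_1=Q_2=Q$ and $q=\mathbf 1_\Omega(\beta_1-\beta_2)/\tilde\gamma$. It gives $\beta_1=\beta_2$. ∎

**4.5 Dielectric cylinders.** The case $\beta=1$ is not covered by Theorem 4.2, since then $b=0$.

**THEOREM 4.5.** *Let $\beta_1=\beta_2=1$, and let $\gamma_1,\gamma_2\in C^{1,1}(\mathbb R^2)$ have contrasts of one sign. If the two media have the same backscattering data, then $\gamma_1=\gamma_2$.*

Indeed, by Theorem 3.2(iii) and Proposition 4.1 with $N_0=3$, the form $M^{\flat1}-M^{\flat2}$ has finite rank on $\mathcal P$. Each $M^j-M^{\flat j}$ has rank at most one, so $M^1-M^2$ has finite rank on $\mathcal P$ too.

Put $Q_j=\gamma_j^{-1/2}\Delta\gamma_j^{1/2}$ and $\varphi_j=\gamma_j^{1/2}u^j$, where $u^j$ solves $\nabla\cdot\gamma_j\nabla u^j=0$ in $D$. Since $\gamma_j=1$ near $\partial D$, Green's formula gives

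$$\int(\gamma_1-\gamma_2)\nabla u^1\cdot\nabla\overline{u^2}\,dx=\int(Q_1-Q_2)\varphi_1\overline{\varphi_2}\,dx .$$

By (2.3) and density, this form has finite rank. Proposition 4.3, on a disc containing $\overline D$, yields $Q_1=Q_2$. Then $(\gamma_1/\gamma_2)^{1/2}$ solves $\nabla\cdot\gamma_2\nabla u=0$ and equals $1$ near $\partial D$. Hence it equals $1$ everywhere. ∎

**4.6 A counter-example.** Theorems 4.2 and 4.4 rest on multiple scattering, and they fail for the linearized problem. The Born approximation to the backscattering amplitude is

$$V_k(e_\theta,e_{-\theta})=-k^2\int(\gamma+\beta-2)\,e^{2ik\theta\cdot x}dx,$$

which depends only on $\gamma+\beta$.

**COUNTER-EXAMPLE 4.6.** Let $\Omega$ be any bounded simply connected Lipschitz domain, and let $0<|s|<1$. Put $\gamma=1+s\mathbf 1_\Omega$ and $\beta=1-s\mathbf 1_\Omega$. All these media have zero backscattering in the Born approximation. By Theorem 4.4, no two of them have the same exact backscattering data.

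## References

[AD] H. Ammari, Y. Deng, H. Kang, H. Lee, Reconstruction of inhomogeneous conductivities via the concept of generalized polarization tensors, arXiv:1211.4495.

[Al] G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, *J. Math. Anal. Appl.* 386 (2012).

[AP] K. Astala, L. Päivärinta, Calderón's inverse conductivity problem in the plane, *Ann. of Math.* 163 (2006).

[AR] A. Alexandrov, G. Rozenblum, Finite rank Toeplitz operators: some extensions of D. Luecking's theorem, arXiv:0805.2693.

[B] A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case, *J. Inverse Ill-Posed Probl.* 16 (2008).

[BIY] E. Blåsten, O. Imanuvilov, M. Yamamoto, Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials, *Inverse Probl. Imaging* 9 (2015).

[CH] T. Christiansen, P. Hislop, Some remarks on resonances in even-dimensional Euclidean scattering, *Trans. Amer. Math. Soc.* 368 (2016).

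[EL] K. El Maddah, M. Lassas, T. Liimatainen, V. Pohjola, T. Tyni, Reconstruction for an inverse scattering problem with a Kerr type nonlinearity, arXiv:2606.13337.

[ER1] G. Eskin, J. Ralston, The inverse backscattering problem in three dimensions, *Comm. Math. Phys.* 124 (1989).

[ER2] G. Eskin, J. Ralston, Inverse backscattering in two dimensions, *Comm. Math. Phys.* 138 (1991).

[GK] I. Gohberg, M. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Amer. Math. Soc., 1969, Chapter V.

[HZ] G. Hu, Y. Zhang, T. Zheng, J. Zou, A Paley–Wiener-type theorem with applications to inverse medium scattering for the Schrödinger equation, arXiv:2610.39142.

[L] D. Luecking, Finite rank Toeplitz operators on the Bergman space, *Proc. Amer. Math. Soc.* 136 (2008).

[MU] R. Melrose, G. Uhlmann, Generalized backscattering and the Lax–Phillips transform, *Serdica Math. J.* 34 (2008).

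[Ra] A. G. Ramm, Uniqueness of the solution to inverse scattering problem with backscattering data, arXiv:1007.2918.

[RU] Rakesh, G. Uhlmann, Uniqueness for the inverse backscattering problem for angularly controlled potentials, *Inverse Problems* 30 (2014).

[S1] P. Stefanov, A uniqueness result for the inverse back-scattering problem, *Inverse Problems* 6 (1990).

[S2] P. Stefanov, Generic uniqueness for two inverse problems in potential scattering, *Comm. Partial Differential Equations* 17 (1992).

[SU] P. Stefanov, G. Uhlmann, Inverse backscattering for the acoustic equation, *SIAM J. Math. Anal.* 28 (1997).

[W] J.-N. Wang, Inverse backscattering problem for the acoustic equation in even dimensions, *J. Math. Anal. Appl.* 220 (1998).
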